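\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\gh}{\mathrm{GH}}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\sep}{sep}

\title{Spencer's theorem without additivity, and covers of the\\ Hamming cube by sets of smaller diameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
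Given $N$ additive set functions with marginal values in $[-1,1]$, Spencer's theorem splits the ground set into two parts whose values differ by $O(\sqrt N)$ for every function. For functions that are not additive, the best known bound has been $O(\sqrt{N\log N})$. The same logarithm separates the known bounds for covering the Hamming cube by sets of nearly full diameter.

We remove this logarithm by proving a dimension-free Borsuk--Ulam theorem for the discrete cube. As consequences, we show that covering $\{\pm1\}^n$ by sets of diameter at most $n-s$ takes $\Theta(s^2)$ sets whenever $s=O(\sqrt n)$, and we extend Spencer's bound to any fixed number of parts. We also determine, up to constants, how far the Gromov--Hausdorff distance from the cube to the circle or the $2$-sphere falls below its trivial upper bound.
\end{abstract}

\section{Introduction}

The discrepancy of a family of set functions measures how evenly the ground set can be divided with respect to all of them at once. Call a real-valued function on the subsets of $[n]$ \emph{Lipschitz} if adding one element changes its value by at most $1$. Spencer~\cite{Spencer} proved that any $N$ additive Lipschitz functions have discrepancy $O(\sqrt N)$, and Hadamard matrices show that this order is optimal.

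Motivated by fair division, Hollender, Manurangsi, Meka, and Suksompong~\cite{HMMS} and Dupr\'e la Tour and Fujii~\cite{DF} recently dropped the assumption of additivity. Combining topological arguments with random rounding, they obtained the bound $O(\sqrt{N\log N})$, and left open whether the logarithm is needed. To our knowledge this is the best previous bound. One difficulty is that the usual proofs of Spencer's theorem fix the elements in stages. After the first stage, a non-additive function has lost the antipodal symmetry on which a topological argument depends.

The same gap appears in a discrete version of Borsuk's problem. For integers $1\le s\le n$, let $b(n,s)$ be the least number of sets of Hamming diameter at most $n-s$ that cover $Q_n=\{\pm1\}^n$. Kalai~\cite[Section 4.4]{Kalai} asked for the value of this quantity. Lov\'asz's theorem on Kneser graphs~\cite{Lovasz} gives $b(n,s)=\Omega(s)$, a bound used by Alon, Hassidim, Lubetzky, Stav, and Weinstein~\cite{AHLSW} for $s$ of order $\sqrt n$. The results of \cite{HMMS,DF} improve it to $\Omega(s^2/\log s)$. In the other direction, Hadamard matrices give covers of size $O(s^2)$. Balogh, Cherkashin, and Kiselev~\cite{BCK} used this construction to color generalized Kneser graphs, and proved it optimal within a restricted class of colorings.

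\paragraph{Quantitative results.}
Our main theorem shows that additivity is not needed for Spencer's bound. A function on $Q_n$ is \emph{$1$-Lipschitz} if it changes by at most $1$ when one coordinate is changed, and \emph{odd} if it changes sign under $x\mapsto -x$.

\begin{theorem}\label{thm:spencer}
Let $n,N\ge1$. For any odd $1$-Lipschitz functions $\psi_1,\dots,\psi_N\colon Q_n\to\R$, there is $x\in Q_n$ with
\[
|\psi_i(x)|\le 12\sqrt N\quad\text{for all } i.
\]
Equivalently, for any Lipschitz set functions $v_1,\dots,v_N$ there is $A\subseteq[n]$ with
\[
|v_i(A)-v_i([n]\setminus A)|\le 24\sqrt N\quad\text{for all } i.
\]
\end{theorem}

This answers Kalai's question up to constants for diameters within $O(\sqrt n)$ of the maximum.

\begin{theorem}\label{thm:cover}
For all $1\le s\le n$ we have $b(n,s)\ge s^2/576$. If $n\ge 2s^2$ then $b(n,s)<4s^2$. For each fixed $K$, we have $b(n,s)=\Theta(s^2)$ in the range $s\le K\sqrt n$.
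\end{theorem}

The generalized Kneser graph $K(2n,n,s)$ has the $n$-element subsets of $[2n]$ as vertices. Two of them are adjacent when they share fewer than $s$ elements. The Hadamard coloring of this graph is optimal, up to a constant, among all colorings.

\begin{corollary}\label{cor:kneser}
If $n\ge4s^2$ then $s^2/576\le\chi(K(2n,n,s))<16s^2$.
\end{corollary}

\paragraph{More parts, and distances to spheres.}
For partitions into $k$ parts, Dupr\'e la Tour and Fujii~\cite{DF} proved the bound $O(\sqrt{N\log(Nk)})$ when $k$ is a prime power. We know of no earlier bound independent of $n$ for other values of $k$. The next theorem holds for every $k$ and has the optimal dependence on $N$, although its dependence on $k$ is worse than theirs.

\begin{theorem}\label{thm:parts}
Let $k\ge2$. For any Lipschitz set functions $v_1,\dots,v_N$ there is a partition of $[n]$ into sets $A_1,\dots,A_k$, possibly empty, with
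\[
|v_i(A_\ell)-v_i(A_{\ell'})|\le 68\sqrt{Nk}\quad\text{for all } i,\ell,\ell'.
\]
\end{theorem}

Let $\overline Q_n$ be the cube with its Hamming metric multiplied by $\pi/n$, so that it has the same diameter as the unit sphere $S^m$ with the geodesic metric. Then $2\,d_\gh(\overline Q_n,S^m)\le\pi$, and we determine the order of the gap in the two lowest dimensions.

\begin{theorem}\label{thm:gh}
As $n\to\infty$,
\[
\pi-2\,d_\gh(\overline Q_n,S^1)=\Theta(n^{-2/3})
\qquad\text{and}\qquad
\pi-2\,d_\gh(\overline Q_n,S^2)=\Theta(n^{-1/2}).
\]
\end{theorem}

\paragraph{Our methods.}
Parts of our argument resemble the work of Harrison and Jeffs~\cite{HJ} on Gromov--Hausdorff distances between spheres, which builds on that of Lim, M\'emoli, and Smith~\cite{LMS}. They cut a sphere into the Voronoi cells of the vertices of a cross-polytope, and \emph{collapse} each cell to a point of an antipodal configuration. When this jumps too far across the boundaries of the cells, they \emph{spread} each cell out instead. Our correspondences follow their collapsing construction, and our covers use similar cells. An analogous spreading turns a counterexample to Theorem~\ref{thm:spencer} into an odd map from the cube to a sphere with very small jumps.

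The new ingredient is a theorem that forbids such maps. For $F=(F_1,\dots,F_M)\colon Q_n\to\R^M$, define the \emph{total jump}
\begin{equation}\label{eq:J}
J(F)=\max_x\ \sum_{i=1}^M\ \max_{y\sim x}|F_i(x)-F_i(y)|,
\end{equation}
where $y\sim x$ means that $x$ and $y$ differ in exactly one coordinate.

\begin{theorem}\label{thm:BU}
For all $n,M\ge1$, every odd map $F\colon Q_n\to S^{M-1}$ has $J(F)\ge1$.
\end{theorem}

This is a discrete relative of the theorem of Dubins and Schwarz~\cite{DS} on the discontinuity of odd maps between spheres. Its proof uses only linear algebra, but it borrows several ideas. The trace computation is modeled on the Atiyah--Bott fixed point formula~\cite{AB} and Witten's deformation~\cite{Witten}. Wang, Xie, and Yu~\cite{WXY} use a deformed Dirac operator in a similar way to prove Gromov's cube inequality. Anticommuting operators on the hypercube are central to Huang's proof of the sensitivity conjecture~\cite{Huang}, and our one-coordinate operator is a version of the Su--Schrieffer--Heeger chain~\cite{SSH}. Finally, our spreading map is built from the barrier function of Batson, Spielman, and Srivastava~\cite{BSS}, in the normalized form that Pesenti and Vladu~\cite{PV} used for the additive Spencer theorem.

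\section{Background}

We write $d$ for Hamming distance, $|\cdot|$ for the Euclidean norm, and $\|\cdot\|_\infty$ for the maximum norm. In $Q_n$ we have $d(x,-y)=n-d(x,y)$. Hence a nonempty set $A\subseteq Q_n$ has diameter at most $n-s$ if and only if $d(A,-A)\ge s$.

A \emph{correspondence} between metric spaces $X$ and $Y$ is a set $R\subseteq X\times Y$ that projects onto both factors. Its \emph{distortion} is the supremum of $|d_X(x,x')-d_Y(y,y')|$ over $(x,y),(x',y')\in R$. For compact spaces, $2\,d_\gh(X,Y)$ is the infimum of the distortions of all correspondences.

A finite set $P\subseteq S^m$ is \emph{antipodal} if $P=-P$. We write $\sep(P)$ for the least distance between two of its points. The \emph{Voronoi cell} of $p\in P$ consists of the points that are at least as close to $p$ as to any other point of $P$. For the vertices $\pm e_1,\dots,\pm e_M$ of the cross-polytope, the cell of $e_i$ consists of the unit vectors whose $i$-th coordinate is positive and of largest absolute value. We say that a nonzero vector lies in a cell if its normalization does.

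To treat $k$ parts we also use $\Z_k^n$. The relation $y\sim x$, the total jump \eqref{eq:J}, and $1$-Lipschitz functions are defined there as they are on $Q_n$. Let $\tau(x)=x+(1,\dots,1)$. For $k=2$ we identify $\Z_2^n$ with $Q_n$, so that $\tau(x)=-x$.

\section{Covers and correspondences induced by antipodal sets}

We begin with the constructions. Let $M\le n$ be a power of two, and let $h_1,\dots,h_M\in\{\pm1\}^M$ be the rows of a Hadamard matrix. Define $H\colon Q_n\to\R^M$ by $H(x)_i=\langle h_i,(x_1,\dots,x_M)\rangle$. Let $C_i$ be the set of $x$ for which $H(x)$ lies in the Voronoi cell of $e_i$. Let $q_i\in Q_n$ be $h_i$ followed by ones. Since $H(q_i)=Me_i$, we have $q_i\in C_i$.

\begin{lemma}\label{lem:cells}
The sets $\pm C_1,\dots,\pm C_M$ cover $Q_n$, and $d(C_i,-C_i)\ge\sqrt M$. Distinct points of $\{\pm q_1,\dots,\pm q_M\}$ are at distance at least $M/2$.
\end{lemma}

\begin{proof}
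The rows are orthogonal, so $|H(x)|=M$ for every $x$. Thus the cells cover $Q_n$, and $H(x)_i\ge\sqrt M$ on $C_i$ while $H(x)_i\le-\sqrt M$ on $-C_i$. Changing one coordinate of $x$ changes $H(x)_i$ by at most $2$, which gives the bound on $d(C_i,-C_i)$. The last statement holds because $h_i$ and $\pm h_j$ differ in $M/2$ coordinates when $i\ne j$.
\end{proof}

\begin{proposition}\label{prop:upper}
If $n\ge 2s^2$ then $b(n,s)<4s^2$. For fixed $K$ and $s\le K\sqrt n$, we have $b(n,s)=O(s^2)$.
\end{proposition}

\begin{proof}
If $n\ge2s^2$, apply Lemma~\ref{lem:cells} with $s^2\le M<2s^2$. Suppose instead that $n<2s^2$ and $s\le K\sqrt n$. A ball of radius $(n-s)/2$ has diameter at most $n-s$. By the central limit theorem it contains at least a fraction $p>0$ of the cube, where $p$ depends only on $K$. Since $2^n(1-p)^{n/p}<1$, a family of $\lceil n/p\rceil=O(s^2)$ balls with independent random centers covers $Q_n$ with positive probability.
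\end{proof}

Next we match the cells of the cube with those of a sphere and collapse in both directions, following \cite[Theorem 3.1]{HJ}.

\begin{proposition}\label{prop:collapse}
For $m\in\{1,2\}$ we have $\pi-2\,d_\gh(\overline Q_n,S^m)=\Omega(n^{-2/(m+2)})$.
\end{proposition}

\begin{proof}
Let $M$ be the largest power of two that is at most $n^{2m/(m+2)}$. Then $M\le n$, and we may assume $M\ge m+1$.

Construct $P=\{\pm p_1,\dots,\pm p_M\}\subseteq S^m$ by starting with the vertices of a cross-polytope and repeatedly adding an antipodal pair as far as possible from the points already chosen. Comparing volumes of caps gives $\sep(P)=\Omega(M^{-1/m})$. Every point of $S^m$ is within $\pi/3$ of a vertex of the cross-polytope, so the Voronoi cells $\pm E_1,\dots,\pm E_M$ of $P$ have diameter at most $2\pi/3$. Define
\[
R=\bigcup_{i=1}^M\pm\big(C_i\times\{p_i\}\big)\ \cup\ \bigcup_{i=1}^M\pm\big(\{q_i\}\times E_i\big),
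\qquad
\varepsilon=\min\Big\{\frac{\sep(P)}2,\ \frac{\pi\sqrt M}{2n}\Big\}.
\]
Then $R$ is a correspondence, $\varepsilon\le\pi/4$, and $\varepsilon=\Omega(n^{-2/(m+2)})$.

We claim that $R$ has distortion at most $\pi-\varepsilon$. Since $R=-R$, and since negating one point replaces a distance $t$ by $\pi-t$ in both spaces, it suffices to show that
\[
\tfrac\pi n\,d(x,-x')+d_{S^m}(y,y')\ge\varepsilon\qquad\text{for all }(x,y),(x',y')\in R.
\]
We may assume $d_{S^m}(y,y')<\varepsilon$. Up to symmetry there are two cases.\smallskip

\noindent\textbf{Case 1:} $x\in C_i$ and $y=p_i$.\\
The pair $(x',y')$ lies in some $\pm(C_j\times E_j)$. As $y'$ is within less than $\sep(P)/2$ of $p_i$, the only cell containing it is $E_i$. Hence $x'\in C_i$, and $d(x,-x')\ge\sqrt M$.\smallskip

\noindent\textbf{Case 2:} $(x,y)\in\{q_i\}\times E_i$ and $(x',y')\in\pm(\{q_j\}\times E_j)$.\\
If $x'=-x$ then $y'\in-E_i$, so $d_{S^m}(y,y')\ge\pi/3>\varepsilon$, contrary to our assumption. Thus $x\neq -x'$, and $d(x,-x')\ge M/2\ge\sqrt M/2$.
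\end{proof}

\section{From collapsing cells to spreading them}

Suppose that $\psi\colon Q_n\to\R^M$ is odd, has $1$-Lipschitz coordinates, and satisfies $\|\psi(x)\|_\infty\ge r>0$ everywhere. Collapsing each cross-polytope cell to its center, with ties broken symmetrically, gives an odd map $Q_n\to\{\pm e_1,\dots,\pm e_M\}$. Any edge along which this map changes forces its total jump to be at least $2$, however large $r$ is. So collapsing alone cannot contradict Theorem~\ref{thm:BU}.

Harrison and Jeffs meet a similar obstacle in \cite[Section 5]{HJ}, and overcome it by spreading each cell along an arc. We spread the vectors of each cell over the corresponding cell of the unit sphere. The point is to do so in a way that lets a coordinate move quickly only when it is large, since few coordinates of a unit vector are large.

\begin{lemma}\label{lem:spread}
Let $a\ge12$ and $r>a\sqrt M$, and put $Y=\{y\in\R^M:\|y\|_\infty\ge r\}$. There is a map $\Sigma\colon Y\to S^{M-1}$ with the following properties.
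\begin{enumerate}
\item[(a)] $\Sigma$ commutes with signed permutations of the coordinates, and $\Sigma_i(y)$ is either zero or of the same sign as $y_i$.
\item[(b)] If $\psi\colon\Z_k^n\to Y$ has $1$-Lipschitz coordinates, then $J(\Sigma\circ\psi)<12/a$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $z>0$ let $g(z)=\max\{a/z-a/r,\,0\}$. Fix $y\in Y$. On the interval $u>\|y\|_\infty$, the function $u\mapsto\sum_i g(u-|y_i|)^2$ is continuous. It decreases from $\infty$ to $0$, strictly so while it is positive. Let $u(y)$ be the unique point at which it equals $1$, and set
\[
z_i=u(y)-|y_i|,\qquad \Sigma_i(y)=\sgn(y_i)\,g(z_i).
\]
Since $g(z_i)\le1$, we have $a/z_i\le1+a/r<2$, and so $z_i>6$ for all $i$. In particular $u(y)>r+6$, which implies
\begin{equation}\label{eq:zero}
g(z_i)=0\quad\text{whenever }|y_i|\le1.
\end{equation}
Thus $|\Sigma_i(y)|=g(z_i)$ for all $i$, and $\Sigma(y)$ is a unit vector. Part (a) is clear from the definition.

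For (b), let $y'\in Y$ satisfy $\|y-y'\|_\infty\le1$, and define $z_i'$ accordingly. We have $u(y)+1-|y_i'|\ge z_i$ for all $i$, so monotonicity gives $u(y')\le u(y)+1$. By symmetry $|u(y)-u(y')|\le1$, and therefore $|z_i-z_i'|\le2$. If $y_iy_i'\le0$, then $|y_i|,|y_i'|\le1$, and $\Sigma_i(y)=\Sigma_i(y')=0$ by \eqref{eq:zero}. Otherwise, using $z_i>6$,
\[
|\Sigma_i(y)-\Sigma_i(y')|=|g(z_i)-g(z_i')|\le\frac{2a}{z_i(z_i-2)}\le\frac3a\Big(\frac a{z_i}\Big)^2.
\]
The last expression does not depend on $y'$. Since $a/z_i\le g(z_i)+a/r$, the triangle inequality in $\R^M$ gives
\[
\sum_{i=1}^M\frac3a\Big(\frac a{z_i}\Big)^2\le\frac3a\Big(1+\frac{a\sqrt M}{r}\Big)^2<\frac{12}a.
\]
Taking $y=\psi(x)$, and letting $y'$ range over the values of $\psi$ at the neighbors of $x$, proves (b).
\end{proof}

\section{A Borsuk--Ulam theorem for the cube}

We prove Theorem~\ref{thm:BU} in a form that also covers partitions into $k$ parts. Throughout this section $X=\Z_k^n$, where $k\ge2$.

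\begin{theorem}\label{thm:general}
Let $T$ be an orthogonal transformation of $\R^M$. Let $V$ be the orthogonal complement of its space of fixed vectors, and let $\pr$ be the orthogonal projection onto $V$. If $F\colon X\to\R^M$ satisfies $F(\tau x)=TF(x)$ for all $x$, then
\[
\min_{x\in X}|\pr F(x)|\le J(F).
\]
\end{theorem}

Theorem~\ref{thm:BU} is the case $k=2$ and $T=-I$. The proof uses two operators: $D$, which moves along the edges of $X$, and $B$, which records the values of $F$. A trace computation gives a vector on which $D$ and a large multiple of $B$ nearly cancel. This requires a large correlation between the two operators, and we show that their correlation is bounded in terms of $J(F)$.

\subsection{The operators}

Let $\N=\{0,1,2,\dots\}$, and let $\Lambda V$ be the exterior algebra of $V$ with its usual inner product. Let $\HH$ be the real inner product space of finitely supported functions
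\[
\phi\colon X\times\N^n\to\Lambda V.
\]
We call $\nu\in\N^n$ a vector of \emph{levels} and write $|\nu|=\nu_1+\dots+\nu_n$. Besides the usual norm $\|\phi\|$, we use
\[
\|\phi\|_*^2=\sum_{x,\nu}(|\nu|+n)\,|\phi(x,\nu)|^2.
\]
Split $\HH=\HH^+\oplus\HH^-$ according to the parity of $|\nu|$ plus the degree in $\Lambda V$. The map $T$ preserves $V$, so it acts on $\Lambda V$. Define the orthogonal operator
\[
(U\phi)(x,\nu)=T\phi(\tau^{-1}x,\nu).
\]
It preserves $\HH^+$ and $\HH^-$.

\paragraph{The operator $D$.}
First consider one coordinate, that is, finitely supported real functions on $\Z_k\times\N$. This space is spanned by the functions $w\otimes\delta_t$, where $t\in\N$ and $w\colon\Z_k\to\R$ is either constant or of mean zero. Define $f$ by
\[
f(w\otimes\delta_{t-1})=\sqrt t\;w\otimes\delta_t,\qquad f(w\otimes\delta_t)=\sqrt t\;w\otimes\delta_{t-1},
\]
where $t=2,4,6,\dots$ if $w$ is constant, and $t=1,3,5,\dots$ if $w$ has mean zero. For constant $w$, put $f(w\otimes\delta_0)=0$.

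Thus the levels are matched in two different ways, and exactly one vector is left unmatched. The operator $f$ is symmetric, commutes with translations of $\Z_k$, and changes the level by one. Each $w\otimes\delta_t$ as above is an eigenvector of $f^2$ with eigenvalue $t$ or $t+1$. The kernel of $f$ is spanned by $1\otimes\delta_0$.

Let $f_j$ be the operator on $\HH$ that applies $f$ in the variables $(x_j,\nu_j)$, and define
\[
D=\sum_{j=1}^n(-1)^{\nu_1+\dots+\nu_{j-1}}f_j.
\]
The $f_j$ commute with one another and $f_j$ changes the parity of $\nu_j$. Hence the summands of $D$ anticommute, and $D^2=\sum_jf_j^2$. We record the properties that follow.
\begin{enumerate}
\item[(D1)] $D$ is symmetric, commutes with $U$, and exchanges $\HH^+$ and $\HH^-$.
\item[(D2)] $\|\phi\|_*^2-n\|\phi\|^2\le\|D\phi\|^2\le\|\phi\|_*^2$ for all $\phi\in\HH$.
\item[(D3)] $\HH$ is the orthogonal direct sum of the eigenspaces of $D^2$. These are finite-dimensional, and the eigenvalues are nonnegative integers. The kernel consists of the functions that are supported on $\nu=0$ and independent of $x$.
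\item[(D4)] If $\phi$ is supported over $x\in X$ and $\phi'$ is supported over $x'\in X$, then $\langle\phi,D\phi'\rangle=0$ unless $x=x'$ or $x\sim x'$.
\end{enumerate}
For (D2) and (D3), note that $D^2$ preserves $\nu$ and has eigenvalues between $|\nu|$ and $|\nu|+n$ on the functions supported at $\nu$. Property (D4) holds because $f_j$ changes no coordinate of $x$ other than $x_j$.

\paragraph{The operator $B$.}
For $v\in V$, let $\gamma(v)$ be the operator on $\Lambda V$ given by exterior multiplication by $v$ plus its adjoint. It is symmetric, depends linearly on $v$, and changes the parity of the degree. It satisfies $\gamma(v)^2=|v|^2I$ and $T\gamma(v)=\gamma(Tv)T$. Define
\[
(B\phi)(x,\nu)=(-1)^{|\nu|}\,\gamma(\pr F(x))\,\phi(x,\nu).
\]
Then $B$ exchanges $\HH^+$ and $\HH^-$. It commutes with $U$, because $\pr F(\tau x)=T\pr F(x)$. Moreover,
\begin{equation}\label{eq:Bnorm}
|(B\phi)(x,\nu)|=|\pr F(x)|\,|\phi(x,\nu)|.
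\end{equation}
We may write $B=\sum_iF_i\,c_i$, where $F_i$ acts by multiplication and $c_i=(-1)^{|\nu|}\gamma(\pr e_i)$. Each $c_i$ is symmetric, acts pointwise in $(x,\nu)$, and has norm at most $1$. It anticommutes with $D$, since $D$ changes the parity of $|\nu|$. Hence $c_iD$ is antisymmetric, and
\begin{equation}\label{eq:anti}
\langle c_i\phi,D\phi\rangle=0\qquad\text{for all }\phi\in\HH.
\end{equation}

\subsection{Initial steps}

For $L>0$, let $\HH_L$ be the sum of the eigenspaces of $D^2$ with eigenvalue at most $L$. It is finite-dimensional by (D3). Let $\Pi_L$ be the orthogonal projection onto it.

\begin{lemma}\label{lem:kernel}
For all $L,\mu>0$ there is a unit vector $\phi\in\HH_L$ with $D\phi=-\mu\,\Pi_LB\phi$.
\end{lemma}

\begin{proof}
Let $E=E^+\oplus E^-$ be a finite-dimensional $U$-invariant subspace with $E^\pm\subseteq\HH^\pm$, and put
\[
\str(E)=\tr(U|_{E^+})-\tr(U|_{E^-}).
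\]
If some invertible operator on $E$ commutes with $U$ and exchanges $E^+$ and $E^-$, then $\str(E)=0$. By (D1), the operator $D$ has these properties on each eigenspace of $D^2$ with nonzero eigenvalue. By (D3), the kernel is a copy of $\Lambda V$ on which $U$ acts as $T$. Therefore
\[
\str(\HH_L)=\sum_{p}(-1)^p\tr(T|_{\Lambda^pV})=\det(I-T|_V).
\]
This is nonzero, since $T$ fixes no nonzero vector of $V$. The operator $D+\mu\Pi_LB$ on $\HH_L$ commutes with $U$ and exchanges the two summands, so it cannot be invertible.
\end{proof}

The next lemma is where the total jump enters. Its bound contains no factor depending on the number of neighbors of a vertex.

\begin{lemma}\label{lem:jump}
For all $\phi\in\HH$ we have $|\langle B\phi,D\phi\rangle|\le J(F)\,\|\phi\|\,\|\phi\|_*$.
\end{lemma}

\begin{proof}
For $S\subseteq X$, let $\phi_S$ agree with $\phi$ over $S$ and vanish elsewhere. Fix $i$ and $t\in\R$, and let $S=S_{i,t}=\{x:F_i(x)>t\}$. Let $I_{i,t}$ be the set of points of $S$ with a neighbor outside $S$. Let $O_{i,t}$ be the set of points outside $S$ with a neighbor in $S$. Applying \eqref{eq:anti} to $\phi_S$, and then (D4), we obtain
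\[
\langle c_i\phi_S,D\phi\rangle=\langle c_i\phi_S,D\phi_{X\setminus S}\rangle=\langle c_i\phi_{I_{i,t}},D\phi_{O_{i,t}}\rangle.
\]
By (D2), the absolute value of this quantity is at most $\|\phi_{I_{i,t}}\|\,\|\phi_{O_{i,t}}\|_*$.

With $t_i=\min F_i$, we have $F_i=t_i+\int_{t_i}^\infty\mathbf 1_{S_{i,t}}\,dt$. The constant $t_i$ contributes nothing to $\langle F_ic_i\phi,D\phi\rangle$, by \eqref{eq:anti}. Summing over $i$ and applying the Cauchy--Schwarz inequality gives
\begin{align*}
|\langle B\phi,D\phi\rangle|
&\le\sum_i\int_\R\|\phi_{I_{i,t}}\|\,\|\phi_{O_{i,t}}\|_*\,dt\\
&\le\Big(\sum_i\int_\R\|\phi_{I_{i,t}}\|^2\,dt\Big)^{1/2}\Big(\sum_i\int_\R\|\phi_{O_{i,t}}\|_*^2\,dt\Big)^{1/2}.
\end{align*}
A point $x$ lies in $I_{i,t}$ exactly when $\min_{y\sim x}F_i(y)\le t<F_i(x)$. It lies in $O_{i,t}$ exactly when $F_i(x)\le t<\max_{y\sim x}F_i(y)$. Each of these ranges of $t$ has length at most $\max_{y\sim x}|F_i(x)-F_i(y)|$, and for every $x$ these bounds sum over $i$ to at most $J(F)$. Both squared norms are sums of contributions from the individual points $x$. So the two expressions in parentheses are at most $J(F)\|\phi\|^2$ and $J(F)\|\phi\|_*^2$, respectively.
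\end{proof}

\subsection{The proof of Theorem \ref{thm:general}}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Let $\rho$ and $\rho'$ be the minimum and maximum of $|\pr F|$. Given $\mu>0$, set $L=\mu^3$, and take $\phi$ from Lemma~\ref{lem:kernel}. Put $\beta=\|\Pi_LB\phi\|$, so that $\beta\le\rho'$ by \eqref{eq:Bnorm}. We have
\[
\|D\phi\|=\mu\beta,\qquad\langle B\phi,D\phi\rangle=-\mu\beta^2,\qquad\|\phi\|_*\le\mu\beta+\sqrt n,
\]
where the last inequality comes from (D2). Lemma~\ref{lem:jump} now gives
\begin{equation}\label{eq:up}
\beta^2\le J(F)\Big(\beta+\frac{\sqrt n}\mu\Big).
\end{equation}

It remains to see that the projection $\Pi_L$ loses very little. The vector $B\phi-\Pi_LB\phi$ lies in the eigenspaces of $D^2$ with eigenvalue greater than $L$. By (D2) and \eqref{eq:Bnorm},
\[
L\,\|B\phi-\Pi_LB\phi\|^2\le\|DB\phi\|^2\le\|B\phi\|_*^2\le\rho'^{\,2}\|\phi\|_*^2\le\rho'^{\,2}(\mu\rho'+\sqrt n)^2.
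\]
Since $\|B\phi\|\ge\rho$, it follows that
\begin{equation}\label{eq:down}
\beta^2\ge\rho^2-\frac{\rho'^{\,2}(\mu\rho'+\sqrt n)^2}{\mu^3}.
\end{equation}
Let $\mu\to\infty$ along a sequence on which $\beta$ converges, say to $\beta_\infty$. Then \eqref{eq:up} gives $\beta_\infty\le J(F)$, and \eqref{eq:down} gives $\beta_\infty\ge\rho$.
\end{proof}

\begin{remark}
Theorem~\ref{thm:BU} is sharp up to a factor of $2$. When $n=M$ is a power of two, the odd map $F=H/n$ takes values in the unit sphere and has $J(F)=2$.
\end{remark}

\section{Proving the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:spencer}]
Let $\psi=(\psi_1,\dots,\psi_N)$ and $r=\min_x\|\psi(x)\|_\infty$. If $r>12\sqrt N$, apply Lemma~\ref{lem:spread} with $a=12$ and $M=N$. Then $\Sigma\circ\psi$ is an odd map $Q_n\to S^{N-1}$ with total jump less than $1$, contradicting Theorem~\ref{thm:BU}.

To pass between the two formulations, identify $x$ with $A=\{j:x_j=1\}$. Given $v_i$, take $\psi_i(x)=\frac12\big(v_i(A)-v_i([n]\setminus A)\big)$. Given $\psi_i$, take $v_i(A)=\psi_i(x)$.
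\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cover}]
Let $A_1,\dots,A_N$ be nonempty sets of diameter at most $n-s$ that cover $Q_n$. The functions
\[
\psi_i(x)=\tfrac12\big(d(x,-A_i)-d(x,A_i)\big)
\]
are odd and $1$-Lipschitz, and $\psi_i\ge s/2$ on $A_i$. Theorem~\ref{thm:spencer} gives $s/2\le12\sqrt N$, that is, $N\ge s^2/576$. The upper bounds are Proposition~\ref{prop:upper}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:kneser}]
Identify $[2n]$ with $[n]\times\{\pm1\}$, and send $x\in Q_n$ to $\{(j,x_j):j\in[n]\}$. The images of $x$ and $y$ share $n-d(x,y)$ elements. So each color class pulls back to a set of diameter at most $n-s$, and $\chi\ge b(n,s)$.

Conversely, regard the $n$-element sets as points of $Q_{2n}$. Two of them sharing $c$ elements are at distance $2n-2c$. Hence $\chi\le b(2n,2s)$, which is less than $16s^2$ when $n\ge4s^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:parts}]
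A point $x\in\Z_k^n$ gives the partition $A_\ell=\{j:x_j=\ell\}$, with $\ell\in\Z_k$. Let $m_i(x)$ be the $\lceil k/2\rceil$-th smallest of the $k$ numbers $v_i(A_\ell)$, and define
\[
\psi_{i,\ell}(x)=\tfrac12\big(v_i(A_\ell)-m_i(x)\big).
\]
Both $v_i(A_\ell)$ and $m_i$ are $1$-Lipschitz in $x$, so $\psi_{i,\ell}$ is too. View $\psi(x)$ as an $N\times k$ matrix. Then $\psi(\tau x)=T\psi(x)$, where $T$ shifts the columns cyclically. The associated projection $\pr$ subtracts from each row its mean.

Suppose that $r=\min_x\|\psi(x)\|_\infty>17\sqrt{Nk}$. Apply Lemma~\ref{lem:spread} with $a=17$ and $M=Nk$, and put $F=\Sigma\circ\psi$. Then $F(\tau x)=TF(x)$ and $J(F)<12/17$.

By the choice of $m_i$ and part (a) of the lemma, each row $w$ of $F(x)$ has at most $k/2$ positive entries and at most $k/2$ negative entries. By Cauchy--Schwarz, $(\sum_\ell w_\ell)^2\le\frac k2|w|^2$. Subtracting the mean therefore leaves a row of squared norm at least $|w|^2/2$. So $|\pr F(x)|\ge1/\sqrt2>12/17$ for all $x$, contradicting Theorem~\ref{thm:general}.

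Hence some $x$ has $|v_i(A_\ell)-m_i(x)|\le34\sqrt{Nk}$ for all $i$ and $\ell$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gh}]
Let $m\in\{1,2\}$. Proposition~\ref{prop:collapse} bounds the gap from below. For the other direction, suppose that a correspondence between $\overline Q_n$ and $S^m$ has distortion at most $\pi-\varepsilon$, with $\varepsilon>0$.

Cover $S^m$ by $O(\varepsilon^{-m})$ sets of diameter at most $\varepsilon/2$. For each of them, the vertices related to one of its points form a set of diameter at most $\pi-\varepsilon/2$ in $\overline Q_n$. These sets cover the cube and have Hamming diameter at most $n-\lceil\varepsilon n/2\pi\rceil$. Theorem~\ref{thm:cover} gives $\varepsilon^2n^2=O(\varepsilon^{-m})$, and so $\varepsilon=O(n^{-2/(m+2)})$.
\end{proof}

\section{Conclusion}

We have shown that Spencer's bound holds for arbitrary Lipschitz set functions, and we have determined $b(n,s)$ up to constants for $s=O(\sqrt n)$. We have not determined it up to constants for larger $s$. In that range, Kleitman's diameter theorem~\cite{Kleitman} gives a lower bound of $\exp(\Omega(s^2/n))$. Improving this by a factor of $n$ would follow from a non-additive version of Spencer's bound for many functions.

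\begin{question}
If $N\ge2n$, can the bound in Theorem~\ref{thm:spencer} be replaced by $O\big(\sqrt{n\log(N/n)}\big)$?
\end{question}

Moving one element affects only two of the $k$ parts of a partition, and our proof of Theorem~\ref{thm:parts} makes no use of this.

\begin{question}
Does Theorem~\ref{thm:parts} hold with a bound $O(\sqrt N)$ that is independent of $k$?
\end{question}

Finally, our argument takes place in a space of exponential dimension, and it does not give an efficient way to find the partition.

\begin{question}
Can a set as in Theorem~\ref{thm:spencer} be found with polynomially many evaluations of $v_1,\dots,v_N$?
\end{question}

\end{document}
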